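\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,enumerate,float,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\free}{{\mathcal E}}
\newcommand{\ball}{{B^d}}
\newcommand{\fad}{\mathcal F^\alpha}
\newcommand{\fiso}{\mathcal F^{\rm iso}_d}
\newcommand{\expect}{\mathbf E}
\newcommand{\prob}{\mathbf P}
\newcommand{\comp}{\operatorname{comp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\He}{\operatorname{He}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\rho}{{\varrho}}
\def\a{{\alpha}}
\def\e{{\varepsilon}}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[2]{\left\Vert #1 \right\Vert_{#2}}
\newcommand{\set}[1]{\left\{#1\right\}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
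\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\floatstyle{boxed}\newfloat{alg}{htb}{loa}
\floatname{alg}{Algorithm}

\begin{document}

\title[Optimality of Markov chain Monte Carlo]
{Markov chain Monte Carlo is optimal\\ for logconcave integration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove lower bounds for all adaptive randomized methods which compute the
expectation of a bounded function with respect to an unnormalised logconcave
density on $\R^d$. Up to logarithmic factors, an error $\e$ requires
$d^2\e^{-2}$ function values, even for the uniform distribution on a symmetric,
nearly isotropic convex body. This is the cost of Markov chain Monte Carlo after
its burn-in. For densities on the unit ball whose logarithm is concave and
$\a$-Lipschitz, the complexity is $(1+\a^2/d)\,\e^{-2}$ if $\a\le d/2$ and, apart
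from the burn-in, $d^2\e^{-2}$ if $\a\ge d^{3/2}$. For $2d\le\a\le d^{3/2}$ it is
at least $\a^{4/3}\e^{-2}$.
\end{abstract}

\maketitle

\section{Problem description, Introduction}\label{intro}

Let $\rho$ be a logconcave density on $\Omega\subset\R^d$ with unknown
normalisation, and let $\mu_\rho$ be the corresponding probability measure. We
want to compute
\[
S(f,\rho)=\frac{\int_\Omega f(x)\rho(x)\,dx}{\int_\Omega\rho(x)\,dx},
\qquad \abs f\le1,
\]
where exact values of $f$ and $\rho$ are given by an oracle. A method
$\widehat S$ may be randomized, may choose its nodes adaptively, and may compute
without restriction between two oracle calls. Its error is
\[
e(\widehat S,(f,\rho)):=\bigl(\expect\,|\widehat S(f,\rho)-S(f,\rho)|^2\bigr)^{1/2},
\]
and its cost is the expected number of oracle calls. For a class $\F$ of pairs
$(f,\rho)$ let $\comp(\e,\F)$ be the least worst case cost at which error $\e$
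can be guaranteed on $\F$. We always assume $d\ge2$ and $0<\e\le1/10$.

Two classes are considered. In $\fad(\ball)$ the domain is the Euclidean unit
ball $\ball$, and $\log\rho$ is concave and $\a$-Lipschitz. These densities were
introduced by Math\'e and Novak \cite{MN}. In $\fiso$ the density is the
indicator function of a convex body from
\[
\K_d:=\set{K:\ K=-K,\ \ \ball\subset K\subset\sqrt d\,\ball,\ \
\tfrac12I\preceq\operatorname{Cov}(K)\preceq2I},
\]
where $\operatorname{Cov}(K)$ is the covariance matrix of the uniform
distribution. In both classes $f$ is any measurable function with $\abs f\le1$.

Rudolf \cite{Rud} proved that a lazy reversible Markov chain with conductance
$\varphi$ reaches error $\e$ with $100\,\varphi^{-2}\e^{-2}$ steps after a
burn-in. For the Metropolis algorithm this gives
\[
\comp(\e,\fad(\ball))\le C\,d\,\max\set{d,\a^2}\,(\e^{-2}+\a).
\]
In this bound, as in those for other chains, $\e^{-2}$ is \emph{multiplied} by a
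power of the dimension. One may hope that this is a defect of Markov chains. A
better method could first learn about $\rho$ and $f$ at polynomial cost, and then
use importance sampling or control variates to finish with $O(\e^{-2})$ further
values. We show that this is impossible and find the correct factor.

We write $\lesssim$ and $\gtrsim$ for inequalities which hold up to a factor
$\log^C(d/\e)$, and $\approx$ if both hold. Here and below $c$ and $C$ are
positive absolute constants. For convex bodies the result is
\[
d^2\,\e^{-2}\ \lesssim\ \comp(\e,\fiso)\ \lesssim\ d^2\,\e^{-2}+d^3 .
\]
The upper bound comes from known Markov chains, and $d^3$ pays for their start.
For the unit ball we prove
\begin{equation}\label{kappa}
\comp(\e,\fad(\ball))\gtrsim\frac{\kappa(d,\a)}{\e^2},\qquad
\kappa(d,\a):=\begin{cases}1+\a^2/d,&\a<2d,\\
\min\set{\a^{4/3},d^2},&\a\ge2d.\end{cases}
\end{equation}
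This is sharp for $\a\le d/2$. It is also sharp for $\a\ge d^{3/2}$, up to the
additive term $d^3$ and powers of $\log\a$. For $d/2<\a<d^{3/2}$ we do not
determine the complexity. The bounds do show that the factor in front of
$\e^{-2}$ jumps from $d$ to at least $d^{4/3}$ between $\a=d/2$ and $\a=2d$.

Let us compare this with earlier lower bounds. The order $\e^{-2}$ is classical,
see \cite{Bak,Nov}. The stronger bound for logconcave densities in \cite{MN}
concerns only non-adaptive methods. Rademacher and Vempala \cite{RV} showed that
volume computation needs almost $d^2$ membership queries, and Vempala \cite{Vem}
showed the same for one uniform sample. Their bodies are not isotropic, and a
cost of this kind could be part of the burn-in. The closest result is due to Liu,
Peng, Stepin and Tang \cite{LPST}. They prove that almost $d^3$ queries are needed
to locate the centroid of a random polytope. About $d$ samples would do this, so
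these samples cost almost $d^2$ queries each. However, an integration method need
not produce samples, and it can concentrate on the given $f$. If the centroid is
written as $d$ integrals of accuracy $\e=d^{-1/2}$, their bound gives only the
order $d\,\e^{-2}$ for one integral.

The paper is organized as follows. Section~\ref{basics} introduces a random
polytope with Gaussian facets. Such polytopes go back to Nazarov \cite{Naz} and
were used for oracle lower bounds in \cite{DS,LPST}. A fixed unit vector violates
about $k$ of the constraints, whereas the target measure lives on directions which
violate none. Section~\ref{probes} contains the main new argument: with $T$ oracle
calls one finds at most about $T/k^2$ well separated directions of the latter
kind. In Section~\ref{error_bounds} we construct an integrand for which $\e^{-2}$
such directions have to be found. In Section~\ref{appl} we choose $k$ for the two
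classes, prove the upper bounds, and deduce a limit on the spectral gap and the
conductance of arbitrary Markov chains.

\section{Notation and basics}\label{basics}

The construction takes place in $\R^m$, where $m\le d$ is chosen later. Let
$\gamma$ be the standard Gaussian measure on $\R^m$ and $\sigma$ the uniform
distribution on the unit sphere $\Sp$. The Euclidean norm is $\abs x$, and
$x\cdot y=\sum_jx_jy_j$, without conjugation for complex vectors. On $\Sp$ we use
$\dist(x,z):=\min\set{\abs{x-z},\abs{x+z}}$. For $z\in\Sp$ and $u>0$ put
\[
C_z(u):=\set{a\in\R^m:\abs{a\cdot z}>u},\qquad p(u):=\gamma(C_z(u)).
\]
Then $-p'(u)=\sqrt{2/\pi}\,e^{-u^2/2}$, and for $x,z\in\Sp$ we have the standard
estimates
\begin{gather}
u\le-p'(u)/p(u)\le u+1/u,\qquad p(u)\le2e^{-u^2/2},\label{mills}\\
\gamma(C_x(u)\cap C_z(u))\le4\exp\bigl(-u^2/(1+\abs{x\cdot z})\bigr),\label{overlap}\\
\sigma\set{z:\abs{x\cdot z}>1/2}\le2e^{-m/8}.\label{cap}
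\end{gather}
For \eqref{overlap} note that one of the numbers $\abs{a\cdot(x\pm z)}$ has to
exceed $2u$.

We need three facts about the Hermite polynomials $\He_\nu$, normalised by
$\int\He_\nu^2\,d\gamma=\nu!$ for a multi-index $\nu$; see \cite[Chapters 4
and 5]{Jan}. Let $0<\lambda\le1/2$. Mehler's formula gives for $v\in\R^r$
\begin{equation}\label{mehler}
\sum_\nu\lambda^{\abs\nu}\frac{\He_\nu(v)^2}{\nu!}
=(1-\lambda^2)^{-r/2}e^{\lambda\abs v^2/(1+\lambda)}\le e^{\lambda(r+\abs v^2)}.
\end{equation}
Nelson's hypercontractive inequality states that
\begin{equation}\label{nelson}
\sum_\nu\frac{\lambda^{\abs\nu}}{\nu!}\Bigl(\int F\He_\nu d\gamma\Bigr)^2
\le\norm F{L_{1+\lambda}(\gamma)}^2 .
\end{equation}
Finally, a complex valued polynomial $F$ of degree $j$ in Gaussian variables obeys
\begin{equation}\label{moments}
\norm Fq\le q^{j/2}\norm F2,\qquad q\ge2.
\end{equation}

From now on $t\ge t_0$ is an integer, where $t_0$ is a sufficiently large absolute
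constant. Inequalities which hold for large $t$ are used without comment. In the
application $t$ is a power of $\log(d/\e)$. The dimension $m$, a real parameter
$k$ and the number $T\ge1$ of oracle calls satisfy
\begin{equation}\label{param}
t^{25}\le k\le m/t^4,\qquad m,\,T\le\exp(t^{1/3}).
\end{equation}
We write $C_z=C_z(t)$, $p=p(t)$ and $M:=\lceil k/p\rceil$. Then
\begin{equation}\label{sizes}
k\le Mp\le k+1,\quad Tp\le\tfrac12,\quad TM\le e^{t^2},\quad 1+\log M\le t^2 .
\end{equation}
Let $A=(a_1,\dots,a_M)$ consist of independent vectors with law $\gamma$. Define
\[
h(x):=\max_i\abs{a_i\cdot x},\qquad\norm xA:=\max\set{h(x),\,t\abs x},
\]
\[
K_A:=\set{x\in\R^m:\norm xA\le t\sqrt m},\qquad\free:=\set{z\in\Sp:h(z)\le t}.
\]
The directions in $\free$ are called \emph{free}. Thus $z$ is free if no $a_i$
lies in $C_z$. We call $A$ \emph{regular} if $\max_i\abs{a_i}\le2\sqrt m$ and
$K_A\in\K_m$. A \emph{profile} is a measurable function
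$\Lambda:[t,\infty)\to[0,1]$ with
\begin{equation}\label{profile}
\Lambda(t)=1,\qquad\Lambda(u)\le e^{-kt^2(u-t)}+e^{-kt}.
\end{equation}

\begin{lemma}\label{typical}
Let $\Lambda$ be a profile and let $\pi_A$ be the probability measure on $\Sp$
whose density with respect to $\sigma$ is proportional to $\Lambda(\norm zA)$.
With probability at least $0.99$ the family $A$ is regular,
$\pi_A(\free)\ge0.9$ and $\pi_A\le2e^{2k}\sigma$.
\end{lemma}

\begin{proof}
Let $\mu$ be either $\sigma$ or the uniform distribution on $B^m$. For
$\abs\phi\le1$ put $Y_\phi:=\int\phi\,1_{\set{h\le t}}\,d\mu$. For $\abs x\le1$
we have $\prob(h(x)\le t)\ge(1-p)^M\ge e^{-2k}$. Suppose that the directions of
$x,x'\in B^m$ have an inner product of modulus at most $1/2$. By \eqref{overlap},
\[
\abs{\frac{\prob(h(x)\le t,\ h(x')\le t)}{\prob(h(x)\le t)\,\prob(h(x')\le t)}-1}
\le CM\bigl(e^{-2t^2/3}+p^2\bigr)\le e^{-t^2/7}.
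\]
The other pairs are controlled by \eqref{cap}. Hence
\[
\Var Y_\phi\le\bigl(e^{-t^2/7}+2e^{4k-m/8}\bigr)(\expect Y_1)^2
\le e^{-t^2/8}(\expect Y_1)^2 .
\]
By Chebyshev's inequality, with probability at least $1-1/t$ all the variables
$Y_1$ and $Y_{x_ix_j}$, for both choices of $\mu$, are within
$m^{-3}\expect Y_1$ of their means. We work on this event.

For the ball, rotational invariance gives
$\expect Y_{x_ix_j}=\delta_{ij}\,c_m\,\expect Y_1/m$. Here $0.9\le c_m\le1$,
because $\set{\abs x\le0.99}$ contributes at most the fraction $e^{2k}0.99^m$ of
$\expect Y_1$. Since $K_A=\sqrt m\,(B^m\cap\set{h\le t})$, the matrix
$\operatorname{Cov}(K_A)$ differs from $c_mI$ by at most $C/m$ in operator norm.
Moreover $\max_i\abs{a_i}\le2\sqrt m$ with probability at least $1-Me^{-m/2}$, and
then $B^m\subset K_A$. This gives regularity.

For the sphere put $F(u):=\prob(h(z)\le u)=(1-p(u))^M$. We have
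$\sigma(\free)\ge F(t)/2\ge e^{-2k}/2$, which implies $\pi_A\le2e^{2k}\sigma$. By
\eqref{mills}, $(\log F)'\le2kt$ on $[t,\infty)$. Therefore
\begin{align*}
\expect\int_{\Sp\setminus\free}\Lambda(\norm zA)\,\sigma(dz)
&\le e^{-kt}+\int_0^\infty kt^2e^{-kt^2s}\bigl(F(t+s)-F(t)\bigr)\,ds\\
&\le e^{-kt}+\frac{2F(t)}{t-2}\le\frac{4F(t)}t .
\end{align*}
So the integral over $\Sp\setminus\free$ exceeds $F(t)/20$ with probability at
most $80/t$. If it does not, then $\pi_A(\free)\ge0.9$.
\end{proof}

\section{Probes and free directions}\label{probes}

In this section a randomized method chooses $T$ points $z\in\Sp$ adaptively and
receives $\norm zA$ for each of them. We show that every free direction which it
finds is surrounded by many vectors $a_i$ about which it has learned much, and
that there are few such vectors altogether.

We split an oracle call into $M$ \emph{probes} as in Algorithm~\ref{probe_alg},
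and we keep a record of all their outcomes.

\begin{alg}[ht]
\begin{enumerate}
\item \texttt{put $u:=t$ and choose a new uniformly random order of $1,\dots,M$;}
\item \texttt{for each $i$ in this order do}
\begin{itemize}
\item \texttt{if $\abs{a_i\cdot z}\le u$ then record a miss;}
\item \texttt{else record a hit and the value $a_i\cdot z$; put $u:=\abs{a_i\cdot z}$;}
\end{itemize}
\item \texttt{return $u$.}
\end{enumerate}
\caption{Evaluation of $\norm zA$ by probes}\label{probe_alg}
\end{alg}

The $j$-th probe of a call can be a hit only if its value is the strict maximum of
the first $j$ values, which has probability at most $1/j$. So the total number $R$
of hits satisfies
\begin{equation}\label{hits}
\expect R\le T(1+\log M)\le t^2T .
\end{equation}

The \emph{history} after $s$ probes consists of their outcomes, all the random
orders, and the random numbers of the method. Each probe concerns only one $a_i$.
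By induction the $a_i$ are therefore independent given the history; this product
structure was used in \cite{RV}. The conditional law of $a_i$ is described by a
\emph{state} $(P,v,Q)$. Here $P$ is the orthogonal projection onto the span of the
directions in which $i$ was hit, $v=Pa_i$, and $Q$ is the intersection of the slabs
given by its misses. Let $\gamma_{P,v}$ be the law of $v+(I-P)\xi$ for
$\xi\sim\gamma$. The conditional law of $a_i$ is
\[
\mu=\gamma_{P,v}(\,\cdot\mid Q),\qquad\text{where}\quad w:=\gamma_{P,v}(Q)>0
\]
almost surely. With $r:=\operatorname{rank}P$ we measure the information in a state
by
\[
\mathcal I:=r+\abs v^2+2\log(1/w).
\]
Put $b:=k/t^{15}$. A state is \emph{light} if $\mathcal I\le b$. An index is
\emph{heavy} from the first time on at which its state is not light. The direction
$z_i$ of the first hit of $i$ is its \emph{anchor}. An index without a hit has
$r=0$ and $w\ge1-Tp\ge1/2$. In particular every heavy index has an anchor.

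\begin{lemma}\label{few_heavy}
The expected number of heavy indices after $T$ calls is at most $5t^{19}T/k$.
\end{lemma}

\begin{proof}
Attach to each index the number $X=w^{-1}\exp(\abs v^2/4-t^2r)$, and freeze it
when the index has become heavy. Consider a probe of an index which is not heavy.
If $Pz=z$, nothing changes. Otherwise let $\zeta$ be the coordinate of $a_i$ along
the unit vector in direction $(I-P)z$. A miss has probability $w'/w$, where $w'$
is the new mass, so it contributes at most $X$ to the expectation of the new value.
A hit reveals $\zeta$, increases $r$ by one and $\abs v^2$ by $\zeta^2$, and leads
to a new mass $w_\zeta$. The conditional density of $\zeta$ is
$(2\pi)^{-1/2}e^{-\zeta^2/2}w_\zeta/w$. Hence hits contribute at most
\[
Xe^{-t^2}(2\pi)^{-1/2}\int_\R e^{-\zeta^2/4}\,d\zeta=\sqrt2\,e^{-t^2}X .
\]
There are $TM\le e^{t^2}$ probes, so at the end $\expect\prod_iX_i\le e^2$.
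Jensen's inequality gives, for the frozen states,
\[
\expect\sum_i\bigl(\abs{v_i}^2/4+\log(1/w_i)\bigr)\le t^2\,\expect R+2 .
\]
With \eqref{hits} we obtain $\expect\sum_i\mathcal I_i\le5t^4T$. Every heavy index
contributes more than $b$ to this sum.
\end{proof}

Next we show that a light state hardly distinguishes a direction $x$ from a strong
random perturbation of it. Let $g\in\C^m$ have independent real and imaginary parts
with law $N(0,I/2)$. Expectations and norms with respect to $g$ alone are written
$\expect_g$ and $\norm\cdot q$. The monomials $g^\nu$ are orthogonal and
$\expect_g\abs{g^\nu}^2=\nu!$. Define $H_j$ by
\begin{equation}\label{gen}
e^{\zeta\,g\cdot a-\zeta^2g\cdot g/2}=\sum_{j\ge0}\zeta^jH_j(g,a),
\qquad\text{i.e.}\quad H_j(g,a)=\sum_{\abs\nu=j}\frac{g^\nu\He_\nu(a)}{\nu!}.
\end{equation}

\begin{lemma}\label{level}
Let $\mu$ be the law given by a light state and let $\phi:\R^m\to\R$ be bounded and
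measurable. Then for all $j\ge0$
\[
\Bigl\Vert\int H_j(g,a)\,\phi(a)\,\mu(da)\Bigr\Vert_2
\le\sqrt e\;b^{j/2}\,\norm\phi{L_{1+1/b}(\mu)} .
\]
\end{lemma}

\begin{proof}
The left hand side does not change under a common rotation of $g$ and $a$. So let
$P$ be the projection onto the first $r$ coordinates, and split $\nu=(\nu',\nu'')$
accordingly. The square of the left hand side is $\sum_{\abs\nu=j}c_\nu^2/\nu!$,
where
\[
c_\nu=\int\phi\He_\nu d\mu
=\He_{\nu'}(v)\int\frac{\phi\,1_Q}{w}\,\He_{\nu''}\,d\gamma_{P,v}.
\]
For $\lambda=1/b$ the sum $\sum_\nu\lambda^{\abs\nu}c_\nu^2/\nu!$ is a product of a
sum over $\nu'$ and a sum over $\nu''$. By \eqref{mehler} and \eqref{nelson} it is
at most
\[
e^{\lambda(r+\abs v^2)}\,w^{-2\lambda/(1+\lambda)}\norm\phi{L_{1+\lambda}(\mu)}^2
\le e^{\lambda\mathcal I}\norm\phi{L_{1+\lambda}(\mu)}^2 .
\]
Since $\lambda\mathcal I\le1$, the claim follows.
\end{proof}

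We need a test function which detects the vectors in $C_x$. Put
\[
J:=6t^6,\quad D:=12t^5,\quad q:=3t^2,\quad\eta:=e^{-q},\quad\tau:=t/\sqrt k,
\]
\[
\psi(s):=\cos^J\Bigl(\frac{s-t-1/t}{t}\Bigr).
\]
For $\abs s\le t$ the cosine has modulus at most $c_0:=\cos(t^{-2})$, where
$c_0\ge1/2$ and $c_0^J\le\eta$. By the product rule, $\psi^{(n)}$ is a sum of $J^n$
terms. Each is bounded by $t^{-n}$ everywhere and by $t^{-n}c_0^{J-n}$ on $[-t,t]$.
Hence
\begin{equation}\label{deriv}
|\psi^{(n)}(s)|\le D^n\bigl(1_{\set{\abs s>t}}+\eta\bigr),\qquad n\ge0,\ s\in\R.
\end{equation}
Moreover $0\le\psi\le1$, and $\psi\ge1/2$ on the interval of length $t/\sqrt J$
which starts at $t+1/t$. There the standard normal density is at least
$e^{-3}tp/2$. So the mean $\bar\psi$ of $\psi$ under $N(0,1)$ satisfies
\begin{equation}\label{mean}
\bar\psi\ge p/(200\,t).
\end{equation}

Write the trigonometric polynomial $\psi$ as $\sum_\omega c_\omega e^{\mathrm
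i\omega s}$. For $y\in\C^m$ define
\[
\psi_y(a):=\sum_\omega c_\omega
\exp\Bigl(\mathrm i\omega\,y\cdot a+\frac{\omega^2}2\,(y\cdot y-1)\Bigr).
\]
The second term in the exponent is a Wick correction, cf.\ \cite[Chapter 3]{Jan}.
For $x\in\Sp$ it vanishes, and $\psi_x(a)=\psi(x\cdot a)$. Its purpose is that
\begin{equation}\label{wick}
\int\psi_y\,d\gamma=\bar\psi\qquad\text{for all }y\in\C^m .
\end{equation}

\begin{lemma}\label{stable}
Let $\mu$ be the law given by a light state, let $E\subset\R^m$ be a Borel set,
$x\in\Sp$ and $y=x+\tau g$. Then
\begin{gather}
\Bigl\Vert\int_E\psi_y\,d\mu\Bigr\Vert_q\le7\bigl(\mu(E\cap C_x)+\eta\bigr),\label{st1}\\
\expect_g\Bigl(\Bigl|\int_E\psi_y\,d\mu\Bigr|-20\,\mu(E)\Bigr)_+\le60\,\eta.\label{st2}
\end{gather}
\end{lemma}

\begin{proof}
We have $y\cdot y-1=2\tau\,x\cdot g+\tau^2g\cdot g$. Using \eqref{gen} with
$\zeta=\mathrm i\omega\tau$ and expanding $\exp(\omega^2\tau\,x\cdot g)$ gives
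\[
\psi_y(a)=\sum_{l,j\ge0}\tau^{l+j}\,\frac{(-x\cdot g)^l}{l!}\,
H_j(g,a)\,\psi^{(j+2l)}(x\cdot a).
\]
This may be integrated termwise, since
$\abs{H_j(g,a)}\le u^{-j}e^{u\abs g\abs a+u^2\abs g^2/2}$ for every $u>0$ by
Cauchy's estimate, and $\mu$ has Gaussian tails. Put
$\theta:=\mu(E\cap C_x)+\eta$. By \eqref{deriv}, the norm of
$1_E(a)\,\psi^{(n)}(x\cdot a)$ in $L_{1+1/b}(\mu)$ is at most
\[
D^n\bigl(\theta^{b/(b+1)}+\eta\bigr)\le D^n\theta\,(\eta^{-1/b}+1)\le2.1\,D^n\theta .
\]
Also $\Vert(x\cdot g)^l\Vert_2=\sqrt{l!}$. We apply H\"older's inequality to each
term, then \eqref{moments} with exponent $2q$, and then Lemma~\ref{level}. This
yields
\[
\Bigl\Vert\int_E\psi_y\,d\mu\Bigr\Vert_q\le2.1\sqrt e\;\theta
\sum_{l,j\ge0}\bigl(\tau\sqrt{2q}\,D^2\bigr)^l\bigl(\tau\sqrt{2qb}\,D\bigr)^j .
\]
The squares of the two ratios are $Ct^{24}/k$ and $864/t$. So both ratios are at
most $1/4$, and \eqref{st1} follows.

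If $\norm Zq\le u$, then
$\expect_g(\abs Z-eu)_+\le\expect_g\abs Z^q/(eu)^{q-1}\le eu\eta$. The choice
$u=7(\mu(E)+\eta)\le14$ gives \eqref{st2}, because $7e\le20$.
\end{proof}

The next lemma is the central step. A fixed direction is free with probability
about $e^{-k}$, but a union bound over the sphere costs $e^{Cm}$, and $m$ is larger
than $k$. We average over $y=\tau g$ instead. Moving the centre of this Gaussian to
$x$ costs only $\tau^{-2}=k/t^2$ in the exponent. This device is known from
PAC-Bayesian margin bounds, see \cite{LST}.

\begin{lemma}\label{local}
With probability at least $1-k^{-2}$ the following holds after $T$ calls. For every
free direction $x$ among the queried points there are at least $k/t^2$ heavy
indices $i$ with $\abs{z_i\cdot x}\ge1-3/t$.
\end{lemma}

\begin{proof}
\emph{Step 1: a supermartingale.}
Fix $y\in\C^m$ and call $z\in\Sp$ \emph{far} if $\abs{z\cdot\Re y}\le1-2/t$. Let
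$\mu_{i,s}$ be the conditional law of $a_i$ after $s$ probes. Define
\[
G_{i,s}(y):=\begin{cases}
1,&\text{if $i$ has an anchor and it is far},\\
1/2,&\text{if $i$ is heavy and its anchor is not far},\\
\max\set{\frac12,\,1-\frac1{40}\Re\int\psi_y\,d\mu_{i,s}},&\text{otherwise}.
\end{cases}
\]
An index never leaves the first two cases. Probe number $s$ changes only the factor
of the probed index, say from $G$ to $G'$. Put
$\Delta_s(y):=(\expect'G'-G)_+$, where $\expect'$ denotes integration over the
outcome of the probe, given the history before it. Since $G\ge1/2$ we have
$\expect'G'\le Ge^{2\Delta_s(y)}$. Hence
\[
W_s(y):=\exp\Bigl(-2\sum_{s'\le s}\Delta_{s'}(y)\Bigr)\prod_{i=1}^MG_{i,s}(y)
\]
is a nonnegative supermartingale. By \eqref{wick} and \eqref{mean} it starts at
$(1-\bar\psi/40)^M\le e^{-k/(8000t)}$. Let $W=W_{TM}$ be its final value. By
Fubini's theorem and Markov's inequality,
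\begin{equation}\label{good}
\expect_gW(\tau g)\le k^2e^{-k/(8000t)}
\end{equation}
with probability at least $1-k^{-2}$.

\emph{Step 2: the correction is small.}
Fix a complete history and any $x\in\Sp$, and let $y=x+\tau g$. We claim that
\begin{equation}\label{defect}
\expect_g\sum_s\Delta_s(y)\le1/2 .
\end{equation}
First note that for each $z\in\Sp$
\begin{equation}\label{misclass}
\prob_g\bigl(\abs{z\cdot\Re y-z\cdot x}\ge1/t\bigr)\le2e^{-k/t^4}\le\eta^2 .
\end{equation}
Consider a probe in direction $z$. We have $\Delta_s=0$ unless the probed index is
in the third case. So assume that it is not heavy. Let $\mu$ and $\mu'$ be its laws
before and after the probe, and put $Z':=\Re\int\psi_y\,d\mu'$. Let $E_1$ be the
set of vectors $a$ which produce a hit, and $E_2$ the set of those which make the
index heavy. These sets do not depend on $y$. For every set $E$ which is determined
by the outcome we have
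\[
\expect'[1_EZ']=\Re\int_E\psi_y\,d\mu .
\]
In particular $G\ge\expect'[1-Z'/40]$ in the third case.

Suppose that the index has no anchor yet and $z$ is far. Then a hit gives $G'=1$,
and a miss leaves the state light. So
\[
40\,G'=40-Z'+1_{E_1}Z'+1_{E_1^c}(Z'-20)_+,\qquad E_1^c\subset E_2^c .
\]
In all other instances of the third case
\[
40\,G'=40-Z'+1_{E_2}(Z'-20)+1_{E_2^c}(Z'-20)_+ .
\]
Together this gives
\begin{align*}
40\,\Delta_s(y)\le{}&1_{\{\text{no anchor, $z$ far}\}}\Bigl|\int_{E_1}\psi_y\,d\mu\Bigr|
+\Bigl(\Bigl|\int_{E_2}\psi_y\,d\mu\Bigr|-20\,\mu(E_2)\Bigr)_+\\
&+\expect'\bigl[1_{E_2^c}(Z'-20)_+\bigr].
\end{align*}
We apply $\expect_g$. By \eqref{st2} the second term gives at most $60\eta$. So does
the third, because $\mu'$ is light on $E_2^c$. For the first term let the index have
no anchor, so that $\mu\le2\gamma$. If $\abs{z\cdot x}\le1-1/t$, then
$E_1\subset C_z$, \eqref{overlap} and \eqref{mills} imply
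\[
\mu(E_1\cap C_x)\le8e^{-t^2/2-t/4}\le p\,e^{-t/5},
\]
and \eqref{st1} gives the bound $7(pe^{-t/5}+\eta)$. If $\abs{z\cdot x}>1-1/t$, then
$z$ is far with probability at most $\eta^2$ by \eqref{misclass}. In this case the
Cauchy--Schwarz inequality and \eqref{st1} give the bound $14\eta$. Thus
$\expect_g\Delta_s(y)\le pe^{-t/5}+4\eta$. The sum over the $TM$ probes is at most
$2Tk\,e^{-t/5}+4e^{-2t^2}$, and \eqref{defect} follows from \eqref{param}.

\emph{Step 3: change of measure.}
Fix a history which satisfies \eqref{good}, and let $x$ be a queried free direction.
All probes of that call were misses at level $t$. So the final laws satisfy
$\mu_{i,TM}(C_x)=0$ for all $i$. Let $N(x)$ be the number of heavy indices with
$\abs{z_i\cdot x}\ge1-3/t$. We estimate $\expect_g[-\log G_{i,TM}(x+\tau g)]$. For
these $N(x)$ indices it is at most $1$. For the other heavy indices it is at most
$\eta^2$ by \eqref{misclass}. For an index which is not heavy it is at most $\eta$,
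by \eqref{st1} and $-\log\max\set{1/2,1-u}\le2\abs u$. With \eqref{defect} we get
\[
\expect_g\log W(x+\tau g)\ge-N(x)-M\eta-1\ge-N(x)-2 .
\]
A translation of $g$ and Jensen's inequality yield
\[
\expect_gW(\tau g)
=\expect_g\Bigl[W(x+\tau g)\,e^{-2x\cdot\Re g/\tau-1/\tau^2}\Bigr]
\ge\exp\bigl(-N(x)-2-k/t^2\bigr).
\]
Comparison with \eqref{good} shows that
\[
N(x)\ge\frac k{8000\,t}-\frac k{t^2}-2\log k-2\ge\frac k{t^2}.\qedhere
\]
\end{proof}

\begin{theorem}\label{search}
Assume \eqref{param}, and let a randomized method evaluate $\norm\cdot A$ at $T$
adaptively chosen points of $\Sp$. Let $N$ be the largest number of free directions
among these points whose mutual distances exceed $5/\sqrt t$. Then
\[
\expect N\le t^{22}\,T/k^2 .
\]
\end{theorem}

\begin{proof}
The inequality $\abs{z_i\cdot x}\ge1-3/t$ means $\dist(z_i,x)\le\sqrt{6/t}$. Since
$2\sqrt6<5$, an anchor satisfies it for at most one of the $N$ directions. On the
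event of Lemma~\ref{local} there are therefore at least $Nk/t^2$ heavy indices.
Outside this event we use $N\le T$. By Lemma~\ref{few_heavy},
$\expect N\le5t^{21}T/k^2+T/k^2$.
\end{proof}

\section{Error bounds}\label{error_bounds}

We now pass from free directions to integrals. For $x\in\R^d$ write $x=(x',x'')$
with $x'\in\R^m$. We say that a class $\F$ \emph{contains the random norm} if there
are densities $\rho_A$ on $\Omega$ and a profile $\Lambda$ such that
\begin{enumerate}[(i)]
\item $\rho_A(x)$ is a fixed function of $x$ and $\norm{x'}A$;
\item under $\mu_{\rho_A}$ the direction $x'/\abs{x'}$ has the law $\pi_A$ of
Lemma~\ref{typical};
\item $(f,\rho_A)\in\F$ whenever $A$ is regular and $f$ is measurable with
$\abs f\le1$.
\end{enumerate}

The integrand has to hide its mean from a method which may inspect very many points
near each free direction that it knows. We use a Gaussian field for which a whole
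cluster of nearby points is worth only a bounded number of observations. Put
$t_1:=4t^{1/6}$ and $p_1:=p(t_1)$. Let $(\Xi(z))_{z\in\Sp}$ be a centred Gaussian
field, independent of $A$, with
\[
\expect\,\Xi(x)\Xi(z)=\gamma\bigl(C_x(t_1)\cap C_z(t_1)\bigr)/p_1 .
\]
This covariance is H\"older continuous, so we can take a continuous version. For a
sign $\vartheta\in\set{-1,1}$ define
\begin{equation}\label{integrand}
f(x):=1_\free(z)\,\sign\bigl(10\,\e\,\vartheta+\Xi(z)\bigr),\qquad z=x'/\abs{x'},
\end{equation}
and $f(x):=0$ if $x'=0$.

\begin{lemma}\label{info}
Assume \eqref{param}. Let a randomized method choose $T$ points $z\in\Sp$
adaptively. For each it receives $\norm zA$ and, if $z$ is free, also
$10\e\vartheta+\Xi(z)$. Let $\prob_\pm$ be the law of its output for
$\vartheta=\pm1$. Then the relative entropy obeys
\[
\operatorname{KL}(\prob_+\,\Vert\,\prob_-)\le800\,t^{22}\,\e^2\,T/k^2 .
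\]
\end{lemma}

\begin{proof}
Condition on $A$ and on the random numbers of the method. Let $x_1,x_2,\dots$ be
the free directions which it queries, and $U:=\bigcup_jC_{x_j}(t_1)$. In
$L_2(\gamma)$ put $u_j:=1_{C_{x_j}(t_1)}/\sqrt{p_1}$. The covariances of the field
at these points are $\langle u_i,u_j\rangle$, and the mean of the observation at
$x_j$ is
\[
10\e\vartheta=\langle u_j,\,10\e\vartheta/\sqrt{p_1}\rangle .
\]
Apply the Gram--Schmidt procedure to the $u_j$, and the same linear operations to
the observations. If $u_j$ lies in the span of its predecessors, the observation is
determined by the earlier ones in the same way for both signs, and we omit it.
Otherwise we obtain a unit vector $e_j$, which is determined by the past, and an
equivalent observation whose law given the past is
$N(10\e\vartheta\langle e_j,1\rangle/\sqrt{p_1},\,1)$. The $e_j$ are orthonormal
and vanish outside $U$. The chain rule for relative entropy and Bessel's inequality
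give
\begin{equation}\label{bessel}
\operatorname{KL}(\prob_+\,\Vert\,\prob_-)
\le\frac{200\,\e^2}{p_1}\,\expect_+\sum_j\langle e_j,1_U\rangle^2
\le\frac{200\,\e^2}{p_1}\,\expect_+\gamma(U).
\end{equation}

Choose $N$ separated directions among the $x_j$ as in Theorem~\ref{search}. By
maximality each $x_j$ is within distance $5/\sqrt t$ of one of them, say of $z$
after a change of sign. If $a\in C_{x_j}(t_1)$, then $a\in C_z(t_1-1/t_1)$ or
$\abs{a\cdot(x_j-z)}>1/t_1$. For $N\ge1$ we conclude from \eqref{mills} and
\eqref{param} that
\[
\gamma(U)\le N\,p(t_1-1/t_1)+2T\exp(-t^{2/3}/800)\le4Np_1 ,
\]
and for $N=0$ the set $U$ is empty. Since $\Xi$ is independent of $A$, we may regard
it as part of the random numbers of the method. Thus Theorem~\ref{search} bounds
$\expect_+N$, and the claim follows from \eqref{bessel}.
\end{proof}

This leads to the main error bound.

\begin{theorem}\label{main}
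Let $t\ge t_0$, $t^{25}\le k\le m/t^4$ and $(m/\e)^2\le\exp(t^{1/3})$. If $\F$
contains the random norm, then
\[
\comp(\e,\F)\ge\frac{k^2}{t^{23}\,\e^2}.
\]
\end{theorem}

\begin{proof}
Suppose that a method has error at most $\e$ and cost at most
$n:=k^2t^{-23}\e^{-2}$ on $\F$. We apply it to $(f,\rho_A)$, with $f$ from
\eqref{integrand}, and stop it after $T:=\lceil100n\rceil$ oracle calls. Then
\eqref{param} holds. By (i), each value of $f$ or $\rho_A$ can be computed from one
query of the kind allowed in Lemma~\ref{info}. So the laws of the output for the two
signs satisfy
\begin{equation}\label{small}
\operatorname{KL}(\prob_+\,\Vert\,\prob_-)\le C/t .
\end{equation}

Now fix $\vartheta$, and fix $A$ in the event of Lemma~\ref{typical}. By (ii),
\[
S(f,\rho_A)=\int_\free\sign\bigl(10\e\vartheta+\Xi(z)\bigr)\,\pi_A(dz).
\]
Each $\Xi(z)$ is standard normal, and $1-p(u)\ge0.68\,u$ for $u\le1$. Hence
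\[
\expect\,[\vartheta\,S(f,\rho_A)]=\pi_A(\free)\,\bigl(1-p(10\e)\bigr)\ge6\e .
\]
The correlation of functions of two jointly normal variables is at most the modulus
of the correlation of these variables. For $\abs{x\cdot z}\le1/2$ the correlation of
$\Xi(x)$ and $\Xi(z)$ is at most $4e^{-2t_1^2/3}/p_1\le\exp(-2t^{1/3})$, by
\eqref{overlap} and \eqref{mills}. With \eqref{cap} and $\pi_A\le2e^{2k}\sigma$ we
get
\[
\Var S(f,\rho_A)\le\exp(-2t^{1/3})+4e^{2k-m/8}\le\e^2/100 .
\]
So $\vartheta S(f,\rho_A)\ge5\e$ with probability at least $0.99$.

By (iii) the input belongs to $\F$. By Markov's inequality the method needs more than
$T$ calls with probability at most $0.01$, and it errs by $5\e$ or more with
probability at most $0.04$. Including the probability $0.01$ from
Lemma~\ref{typical}, the output has the sign $\vartheta$ with probability at least
$0.93$. The total variation distance of $\prob_+$ and $\prob_-$ is therefore at least
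$0.86$. By Pinsker's inequality this contradicts \eqref{small}.
\end{proof}

\section{Application}\label{appl}

In this section we take
\[
t:=\max\set{t_0,\ \lceil8\log^3(d/\e)\rceil},
\]
so that $(m/\e)^2\le\exp(t^{1/3})$ for all $m\le d$. If the value of $k$ chosen
below is smaller than $t^{25}$, then the asserted lower bound follows from the
classical bound $c\,\e^{-2}$ for one fixed density, see \cite{Bak,Nov}. So we may
assume $k\ge t^{25}$.

\subsection{Upper bound by Markov chains}

We first collect known results. Let $\pi$ have a density proportional to $e^{-V}$,
where $V:\R^d\to\R\cup\set\infty$ is closed, convex and given by an oracle. Assume
that a ball $B(x_0,r_0)$ in the level set $\set{V\le\inf V+10d}$ and a bound
$\int\abs{x-x_0}^2\pi(dx)\le R_0^2$ are known. The symbol $\widetilde O$ hides powers
of the logarithms of $d$, $R_0/r_0$ and $1/\delta$.
\begin{enumerate}[(a)]
\item With $\widetilde O(d^3)$ evaluations one finds, with probability at least
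$5/6$, affine coordinates in which the covariance of $\pi$ lies between $I/2$ and
$2I$ and its mean has norm at most $1/2$, see \cite[Theorem 3.1]{LPST}.
\item If $R_0/r_0\le C\sqrt d$, then a point whose law has total variation distance
at most $\delta$ from $\pi$ costs $\widetilde O(d^3)$ evaluations in expectation, see
\cite{KV} and \cite[Section 3.1]{LPST}.
\item If the covariance is at most $Cr_0^2I$, then a suitable number of steps of the
proximal sampler defines a Markov kernel $H$ with the following property. For every
initial law $\nu\le2\pi$, one step of $H$ costs $\widetilde O(d^2)$ evaluations in
expectation, and $\nu H$ has total variation distance at most $\delta$ from $\pi$,
see \cite[Theorem 1.4]{KV}.
\end{enumerate}
In the coordinates from (a), a ball of constant radius around the origin lies in the
level set, so that (b) and (c) apply. Indeed, the level set has mass at least $0.998$
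by \cite[Lemma 5.16]{LV}. Conditioning on it changes the first two moments only
slightly, and a logconcave measure contains its covariance ellipsoid in its support
\cite[Lemma 2.1]{LPST}.

\begin{lemma}\label{upper}
Under these assumptions $\int f\,d\pi$ can be computed with error $\e$, for all
$\abs f\le1$, at cost $(d^2\e^{-2}+d^3)\log^C\bigl((2+R_0/r_0)\,d/\e\bigr)$.
\end{lemma}

\begin{proof}
Apply (a), choose $X_0$ by (b), run the chain $H$ for $n$ steps and average $f$ over
$X_1,\dots,X_n$. Assume that (a) succeeds. Then the law of $X_i$ is within
$(i+1)\delta$ of $\pi$. Put $f_0:=f-\int f\,d\pi$. Both $\pi$ and $(1+f_0/2)\pi$ are
admissible in (c), so $\abs{\int f_0\,H\phi\,d\pi}\le16\delta$ for all
$\abs\phi\le2$. With $\phi=H^{j-i-1}f_0$ we obtain
$\abs{\expect f_0(X_i)f_0(X_j)}\le Cn\delta$ for $i<j$. The mean square error is
therefore at most $4/n+Cn\delta$. Take $n=\lceil C\e^{-2}\rceil$ and $\delta=cn^{-2}$.
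With probability at least $0.99$ every $X_i$ agrees with a coupled point of law $\pi$.
By Markov's inequality, with probability at least $2/3$ the whole procedure stays
within a budget of $\widetilde O(nd^2+d^3)$ calls and errs by at most $\e/2$. We stop
it with output $0$ when the budget is exhausted. The median of $O(\log(1/\e))$
independent runs has error at most $\e$.
\end{proof}

\subsection{Convex bodies}

\begin{theorem}\label{bodies}
For $d\ge2$ and $0<\e\le1/10$ we have
\[
d^2\e^{-2}\lesssim\comp(\e,\fiso)\lesssim d^2\e^{-2}+d^3 .
\]
In particular $\comp(\e,\fiso)\approx d^2\e^{-2}$ for $\e\le d^{-1/2}$.
\end{theorem}

\begin{proof}
Take $m=d$, $k=d/t^4$ and $\rho_A=1_{K_A}$. Then (i) and (iii) are clear. By polar
integration (ii) holds with $\Lambda(u)=(t/u)^m$. This function is at most
$e^{-m(u-t)/(2t)}$ for $u\le2t$ and at most $2^{-m}$ otherwise, so it is a profile.
Now apply Theorem~\ref{main} and Lemma~\ref{upper}.
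\end{proof}

\subsection{Logconcave densities on the unit ball}

For small $\a$ we use the sampler of Gopi, Lee and Liu \cite[Section 2.3]{GLL}. Let
$V$ be convex and $L$-Lipschitz on a known convex set, let $L^2\ge\lambda>0$, and let
a point of the set within distance $D_0$ of the minimizer of
$V(x)+\lambda\abs x^2/2$ be known. Their Markov chain produces a point within total
variation distance $\delta$ of the law with density proportional to
$e^{-V(x)-\lambda\abs x^2/2}$ on this set. The expected number of evaluations of $V$
is
\begin{equation}\label{gll}
O\Bigl(\frac{L^2}\lambda\,\log^2\frac{L^2(d/\lambda+D_0^2)}\delta\Bigr).
\end{equation}

\begin{theorem}\label{unit_ball}
Let $d\ge2$, $\a\ge0$ and $0<\e\le1/10$, and let $\kappa(d,\a)$ be defined by
\eqref{kappa}. Then
\[
\kappa(d,\a)\,\e^{-2}\lesssim\comp(\e,\fad(\ball))
\lesssim(d^2\e^{-2}+d^3)\log^C(3+\a).
\]
If $\a\le d/2$, then
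\[
\comp(\e,\fad(\ball))\approx(1+\a^2/d)\,\e^{-2}.
\]
\end{theorem}

\begin{proof}
We begin with the lower bound. Put $m:=d$ if $\a<2d$ and
$m:=\min\set{d,\lfloor\a^{2/3}\rfloor}$ otherwise. Let
\[
k:=t^{-4}\min\set{\a/\sqrt m,\ m},\qquad\beta:=8kt^2 .
\]
In both cases $1+t^8k^2\ge\kappa(d,\a)/4$. So it suffices to show that $\fad(\ball)$
contains the random norm. Define on $\ball$
\[
\rho_A(x):=\exp\bigl(-\beta\norm{x'}A-\tfrac32d\,\abs{x''}\bigr),
\]
where the second term is absent if $m=d$. This density is logconcave and satisfies
(i). For regular $A$ the first term has Lipschitz constant at most
$2\beta\sqrt m\le\a/4$. The second occurs only if $\a\ge2d$, and then its Lipschitz
constant is at most $3\a/4$. This proves (iii).

We integrate over $x''$ and use polar coordinates for $x'$. This gives (ii) with
\[
\Lambda(u)=\int e^{-\beta r(u-t)}\,\nu(dr),
\]
where the probability measure $\nu$ on $[0,1]$ has a density proportional to
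$r^{m-1}\chi(r)e^{-\beta tr}$. If $m=d$, then $\chi=1$. Otherwise $\chi(r)$ is the
probability that a gamma variable with shape $d-m$ and rate $3d/2$ is at most
$\sqrt{1-r^2}$. The mean of this variable is at most $2/3$, so Markov's inequality
gives $\chi\ge1/5$ on $[0,1/2]$. We only use that $\chi\le1$, and that
$\chi\ge e^{-m/8}$ on $[0,1/2]$. Since $\beta t\le8m/t$,
\[
\nu([0,1/8])\le\frac{8^{-m}}{2^{-m}e^{-m/8-\beta t}}\le e^{-m}\le e^{-kt}.
\]
Hence $\Lambda(u)\le e^{-\beta(u-t)/8}+e^{-kt}$, which is \eqref{profile}.

For the general upper bound put $V=-\log\rho$ on $\ball$ and $V=\infty$ outside. A
point $x^*\in\ball$ with $V(x^*)\le\inf V+1$ can be found with failure probability
$\e^2/8$ by $d^2\log^C((2+\a)d/\e)$ evaluations, see \cite{LSV}. For $r_0=1/(1+\a)$
the ball $B((1-r_0)x^*,r_0)$ lies in $\set{V\le\inf V+3}$. So Lemma~\ref{upper}
applies with $R_0=2$ and error $\e/2$.

Finally let $\a\le d/2$. Let $\pi'$ be the law on $\ball$ with density proportional
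to $\rho(x)e^{-d\abs x^2/8}$. Then $\mu_\rho$ is proportional to $\theta\pi'$, where
\[
\theta(x):=e^{d(\abs x^2-1)/8},\qquad\abs x^{d/4}\le\theta(x)\le1 .
\]
Under $\pi'$, given the direction, the radius has a density whose quotient by
$r^{d/4-1}$ is nondecreasing. Indeed, the logarithmic derivative of this quotient is
at least $3d/(4r)-\a-dr/4\ge0$. So the radius stochastically dominates a variable with
density $(d/4)r^{d/4-1}$ on $[0,1]$, and $\bar\theta:=\int\theta\,d\pi'\ge1/2$. For
independent $X_1,\dots,X_n$ with law $\pi'$ put
$\widehat S:=\sum_jf(X_j)\theta(X_j)/\sum_j\theta(X_j)$. With $S=S(f,\rho)$ we have
\[
\bar\theta\,(\widehat S-S)=\frac1n\sum_j(f(X_j)-S)\theta(X_j)
+(\widehat S-S)\Bigl(\bar\theta-\frac1n\sum_j\theta(X_j)\Bigr).
\]
Both terms have $L_2$-norm at most $2/\sqrt n$, so the error is at most $8/\sqrt n$.
Take $n=\lceil128\,\e^{-2}\rceil$. We generate the $X_j$ by \eqref{gll} with
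$\lambda=d/4$, $L=\max\{\a,\sqrt d\}$, $D_0=1$ and $\delta=\e^2/(8n)$. This adds at
most $4n\delta=\e^2/2$ to the mean square error, and the cost is
$\lesssim(1+\a^2/d)\,\e^{-2}$.
\end{proof}

\begin{rem}
The same proof treats densities $e^{-V(x)-\abs x^2/2}$ on $\R^d$ with a convex,
$L$-Lipschitz function $V$. Take $m=d$, $k=t^{-4}\min\set{L,d}$ and
$V(x)=\beta\norm xA/\sqrt d$. After scaling by $\sqrt d$ the radial weight is
$\chi(r)=e^{-mr^2/2}$ on $[0,\infty)$. We obtain the lower bound
$\min\set{1+L,d}^2\e^{-2}$ up to logarithmic factors. By \eqref{gll} it is sharp for
all $L\le d$.
\end{rem}

\begin{rem}
Some loss depending on $\e$ cannot be avoided in the lower bounds. For fixed $d$ and
$\a$ one can tabulate $\rho$ up to a factor $2$, at a cost which is exponential in $d$
but independent of $\e$. After that, importance sampling needs only $C\e^{-2}$ values.
\end{rem}

\subsection{Spectral gap and conductance}

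The error bound of \cite{Rud} turns a large conductance into a cheap integration
method. Read in the opposite direction, our results limit the spectral gap, and with
it the conductance, of every Markov chain which works on a whole class.

\begin{coro}
Suppose that one algorithm simulates, for every $K\in\K_d$, a lazy Markov chain which
is reversible with respect to the uniform distribution on $K$. Let the spectral gap be
at least $\lambda$, and let each step need at most $\ell\ge1$ oracle calls in
expectation. Then
\[
\ell/\lambda\ge d^2/\log^C(2d).
\]
For the densities of $\fad(\ball)$ the corresponding bound is
$\ell/\lambda\ge\kappa(d,\a)/\log^C((2+\a)d)$. If instead the conductance is at least
$\varphi$, both bounds hold with $\lambda=\varphi^2/2$.
\end{coro}

\begin{proof}
Start with the uniform distribution on $\ball$. Its density with respect to the target
is at most $e^u$, where $u=d\log d$ or $u=2\a$, respectively. Put
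$\e^{-2}:=100(1+u)$. After $n_0$ steps the total variation distance from the target is
at most $e^{u/2-\lambda n_0}$, and an average over $n$ stationary steps has mean square
error at most $2/(\lambda n)$. So error $\e$ is reached at cost
$C\ell/(\lambda\e^2)$. Now compare with Theorems~\ref{bodies} and~\ref{unit_ball}. The
last statement follows from Cheeger's inequality.
\end{proof}

\end{document}
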